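\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\FF}{\widetilde{\mathcal{F}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\MM}{\widetilde{M}}
\newcommand{\TL}{\widetilde{\Lambda}}
\newcommand{\LS}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Taut foliations and almost transverse pseudo-Anosov flows]{Taut Foliations in Dimension Three and Almost Transverse Pseudo-Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57R30, 37D20. Secondary: 37C10, 57K32.}
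\keywords{Taut foliations, subfoliations, funnel property, pseudo-Anosov flows.}

\begin{abstract}
We prove that every transversely oriented taut foliation of a closed oriented hyperbolic $3$-manifold is almost transverse to a pseudo-Anosov flow, as conjectured by Thurston and Calegari. The starting point is a topological condition on a one dimensional subfoliation of a minimal lamination which produces a funnel point in every leaf.
\end{abstract}
\maketitle

\section{Introduction}

Our aim in this article is to produce hyperbolic dynamics from a taut foliation. We look for a pseudo-Anosov flow which crosses the leaves, and we find it by studying one dimensional foliations contained in two dimensional laminations.

The basic example is a hyperbolic $3$-manifold which fibers over the circle. The monodromy is pseudo-Anosov, and its suspension flow is transverse to the fibers. Thurston proposed that this picture should hold for all taut foliations. One has to allow finitely many singular orbits to be opened up into annuli, and the foliation is then called {\em almost transverse} to the flow. The conjecture goes back to \cite{Thu97, Cal06}; see \cite[Conjecture 0.3]{MZ26} for a recent statement. We prove it:

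\begin{theorem}\label{main}
Let $\F$ be a transversely oriented taut foliation of a closed oriented hyperbolic $3$-manifold. Then $\F$ is almost transverse to a pseudo-Anosov flow.
\end{theorem}

No minimality or transverse smoothness is assumed. Flows and transversality are understood in the topological sense, see Section \ref{s.prelim}.

The theorem was proved for $\RR$-covered foliations by Calegari \cite{Cal00} and Fenley \cite{Fen02}, and we use their result in that case. Calegari \cite{Cal03} treated foliations with one sided branching, and Gabai and Mosher treated finite depth foliations, see \cite{Mos96}. In the general case Calegari \cite{Cal06} used the universal circle of Thurston and Calegari--Dunfield \cite{CD03} to construct essential laminations transverse to $\F$. These are the candidates for the stable and unstable laminations of the flow. The articles \cite{Hua24, LMT24, BT25, Bro26} study universal circles and these laminations when a flow is given in advance.

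So one needs to recognize a stable lamination. In the universal cover of a stable leaf the flow lines are quasigeodesics with a common ideal point. This is the {\em funnel property}, which was used to construct Anosov flows in \cite{Cal06, BFP23}. Chanda and Fenley \cite{CF21} showed that a subfoliation by quasigeodesics can fail to have it, in foliations that are not minimal. We show that in a minimal lamination one finds funnel points without any geometric hypothesis:

\begin{theorem}\label{funnel}
Let $\Lambda$ be a minimal essential lamination of a closed oriented hyperbolic $3$-manifold. Suppose that $\Lambda$ has a one dimensional subfoliation $\G$ whose leaf space, in the universal cover of each leaf, branches in at most one direction. Then $\Lambda$ has a subfoliation by geodesics with the funnel property. If $\Lambda$ is a foliation, it is the weak stable foliation of a topological Anosov flow.
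\end{theorem}

Here is an outline of the proofs. The hypothesis of Theorem \ref{funnel} implies that $\G$ has winding number zero along closed geodesics in the leaves. Arguments in the style of Liv\v{s}ic and Gottschalk--Hedlund then give the funnel points (Section \ref{s.funnel}). The flow towards them expands transversely to $\Lambda$ (Section \ref{s.flow}). This applies to a minimal set of Calegari's lamination, subfoliated by its intersection with $\F$ (Section \ref{s.lam}).

Two difficulties remain. First, the closed orbits around a complementary region could have opposite directions, as for the incoherent attractors of Christy. We exclude this in Section \ref{s.periodic}, using a version of the leftmost universal circle built in Section \ref{s.circle}. Second, the flow has no reason to be transverse to $\F$. In Section \ref{s.transverse} we express transversality as a linear inequality and solve it by duality, in the spirit of Sullivan \cite{Sul76}. In Section \ref{s.blowup} we close up the complementary regions along the leaves of $\F$. The annuli appear in this last step.

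\section{Preliminaries}\label{s.prelim}

Throughout, $M$ is a closed oriented hyperbolic $3$-manifold and $\Gamma=\pi_1(M)$. Flows are continuous and have no fixed points. A flow is {\em transverse} to a foliation if there are local charts in which orbits are vertical and leaves are horizontal. A foliation is {\em taut} if some closed transversal meets every leaf.

By pseudo-Anosov we mean topological pseudo-Anosov, and we include Anosov flows. Every expansive flow on a closed $3$-manifold is pseudo-Anosov \cite{IM90, Pat93}. The following notion is due to Mosher \cite{Mos96}, see also \cite{Fen09}.

\begin{definition}\label{d.blowup}
A flow $\Phi^\sharp$ is a {\em dynamic blow up} of a pseudo-Anosov flow $\Phi$ if there is a map $M\to M$, homotopic to the identity and sending oriented orbits of $\Phi^\sharp$ to oriented orbits of $\Phi$, with these properties.
\begin{itemize}
\item It is one to one except over the singular orbits.
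\item The preimage of a singular orbit is the mapping torus of a finite tree, possibly a point. The vertices give closed orbits. The edges give annuli in which orbits spiral from one boundary component to the other.
\item The stable and unstable half leaves of the singular orbit are attached along these closed orbits. Around each of them there are at least four annuli and half leaves, alternately incoming and outgoing.
\end{itemize}
A foliation is {\em almost transverse} to $\Phi$ if it is transverse to a dynamic blow up of $\Phi$.
\end{definition}

\noindent{\bf Essential laminations.} The next facts apply in particular to taut foliations and their minimal sets.

\begin{property}\label{ess}
Let $\Lambda$ be an essential lamination of $M$.
\begin{enumerate}
\item[(a)] The leaves of $\TL$ are properly embedded planes, and each meets a small lamination chart in at most one plaque \cite{GO89}.
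\item[(b)] After an isotopy the leaves are smooth \cite{Cal01}, and they carry a continuously varying hyperbolic metric \cite{Can93}, see also \cite{CD03}. We call it a {\em Candel metric}.
\item[(c)] Some leaf is not simply connected (Gabai, see \cite{Li02}).
\end{enumerate}
\end{property}

By compactness the fundamental groups of the leaves have no parabolic elements. By (a) and exponential growth of area, a half plane in a leaf of $\TL$ is never contained in a bounded neighborhood of a geodesic of $\MM$. If $\Lambda$ is minimal, then each nonempty open subset of $\Lambda$ meets all leafwise balls of some fixed radius.

\begin{lemma}\label{contraction}
Let $\Lambda$ be a minimal essential lamination, or a minimal finite cover of one. Suppose that it is transversely oriented and that its leaves are planes and annuli. Then there are an essential leafwise loop $h$, based at a point $t_*$, and a transversal $I=[t_*,t_1]$ whose interior meets $\Lambda$, such that the iterates of the holonomy of $h$ shrink $I$ to $t_*$.
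\end{lemma}

\begin{proof}
Take the closed geodesic of an annular leaf. Points far out in this leaf have large injectivity radius, and by minimality they accumulate on the geodesic. Hence its holonomy moves points of $\Lambda$ arbitrarily near it. Reversing the loop if necessary, some such point $t_1$ is moved towards the geodesic. Let $t_*$ be the limit of its iterates.
\end{proof}

\noindent{\bf Leaf spaces.} Let $D$ be a simply connected oriented $1$-manifold, possibly not Hausdorff, with its partial order. Two points are joined by a unique {\em zigzag}, formed by them and by the points that separate them. It is a finite sequence of compact intervals, possibly degenerate, traversed alternately upwards and downwards. Consecutive intervals are linked by a {\em jump} between non separated points. It follows that the intersection of two connected open subsets of $D$ is connected.

We say that $D$ {\em branches upwards} if some increasing sequence has two limits. For the leaf space of a foliation of a plane, or of $\FF$, this means that two leaves have disjoint positive sides.

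\begin{lemma}\label{order}
Suppose that $D$ does not branch upwards. Then the points above a given point are totally ordered, and any two points have a common upper bound. If $\gamma$ is an orientation preserving homeomorphism of $D$, one of the following holds:
\begin{enumerate}
\item[(i)] $\gamma L>L$ for all $L$ above some point;
\item[(ii)] there is a cofinal increasing sequence $L_n$ such that either $\gamma L_n=L_n$ for all $n$, or $\gamma L_{n+1}=L_n$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two upward paths from one point cannot part, and a zigzag cannot go down and then up. This gives the first assertions. If $L$ is above both $L_0$ and $\gamma^{-1}L_0$, then $L$ and $\gamma L$ are above $L_0$, so they are comparable. Therefore either the fixed points are cofinal, or all high points move in one direction and their orbits are cofinal.
\end{proof}

In case (i) we say that $\gamma$ is {\em positive on $D$}. For high $L$ the set $\bigcup_{n\in\ZZ}[\gamma^nL,\gamma^{n+1}L]$ is then cofinal and independent of $L$. We call it the {\em top interval} of $D$.

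\section{The funnel property}\label{s.funnel}

Let $\Lambda$ and $\G$ be as in Theorem \ref{funnel}, with a Candel metric. Following \cite{Cal06}, a {\em spine} is an equivariant choice of an ideal point in each leaf of $\TL$, such that the unit vector field pointing at it is continuous. The geodesics ending at a spine form a subfoliation with the funnel property. In this section we construct a spine.

There is at most one. Indeed, the angle between two spines tends to zero as one approaches a third ideal point. So they agree somewhere, and the set where they agree is closed and saturated. Hence a spine on a minimal set of a regular finite cover descends to $\Lambda$, and we may assume that $\G$, the leaves and the transversals are oriented.

Let $g_t$ be a flow along $\G$. Let $X(x)$ be the unit vector at $x$ which points at $g_1(x)$ in the universal cover of the leaf. Measuring angles from $X(x)$ identifies the circle at infinity with $\RR/2\pi\ZZ$. As $x$ moves along a leafwise path $c$, follow the angle of each ideal point continuously. This gives a homeomorphism $T_c$ of $\RR$ which commutes with translation by $2\pi$. Put $w(c)=T_c(0)$. Then $w$ is continuous in $c$, and
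\[ |w(cc')-w(c)-w(c')|\le 2\pi . \]

\begin{lemma}\label{winding}
If $c$ is a loop then $T_c$ has a fixed point. In particular $|w(c)|\le2\pi$.
\end{lemma}

\begin{proof}
We may assume that $c$ corresponds to a nontrivial deck transformation $\gamma$ of a leaf. By Lemma \ref{order} some leaf of $\G$ is equal or comparable to its image under $\gamma$. So after a free homotopy $c$ lifts to an embedded line, with $c(t+1)=\gamma c(t)$, which is a leaf of $\G$ or a transversal to $\G$. In the first case we reverse $c$ if necessary, so that it has the orientation of $\G$.

Consider the periodic vector fields along $c$ that point from $c(t)$ to $c(t+s)$, for $1\le s\le\infty$. For $s=\infty$ the field points at a fixed ideal point. For $s=1$ it is homotopic to $X$ through periodic fields. This is clear if $c$ is a leaf. If $c$ is a transversal, aim at $g_r(c(t+1-r))$ for $0\le r\le 1$; this point is never $c(t)$, since $c$ meets each leaf at most once. So the angle of the fixed ideal point returns to its initial value in $\RR$.
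\end{proof}

The fundamental group of a leaf acts on $\RR$ by the maps $T_c$. Its orbits are bounded, so it fixes the supremum of an orbit. Therefore it fixes an ideal point, and so it is cyclic. Thus all leaves are planes or annuli, and we can take $h$, $t_*$ and $I$ from Lemma \ref{contraction}.

\begin{lemma}\label{bounded}
The function $w$ is bounded on leafwise paths starting at $t_*$.
\end{lemma}

\begin{proof}
The map $T_h$ has fixed points and lifts the boundary action of a hyperbolic isometry. So it sends some compact interval into its own interior. After shrinking $I$, the copies of $h$ starting at points $t\in I$ do the same to this interval. Hence $w(h^n_t)$ is bounded independently of $n$ and $t$, where $h_t^n$ is the copy of $h^n$ starting at $t$.

Let $c$ be a path from $t_*$ to the interior of $I$. For large $n$ the holonomy of $h^n$ followed by $c$ maps $I\cap\Lambda$ into itself and preserves the order, so it has a fixed point $t$. We obtain a loop made of $h^n_t$ and a path very close to $c$. Lemma \ref{winding} now bounds $w(c)$ independently of $c$. Finally, by minimality and compactness, any path can be continued to the interior of $I$ by a path on which $w$ is uniformly bounded.
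\end{proof}

\begin{proposition}\label{spine}
The lamination $\Lambda$ has a spine.
\end{proposition}

\begin{proof}
The maps $T_c$ define a lamination of $\Lambda\times\RR$. By Lemma \ref{bounded} it has a compact minimal set $K$, which projects onto $\Lambda$. It suffices to prove that each fiber $K_x$ is a point.

The function $x\mapsto\max K_x$ is upper semicontinuous, so it is continuous at some $x_0$. Its graph is saturated, hence dense in $K$. Therefore $K_{x_0}$ is a point.

Suppose that some fiber has two points. An arc at infinity subtends an angle of at least $\pi$ from every point of a half plane. So the closed set $\{x: \operatorname{diam}K_x\ge\pi\}$ contains the image of a half plane. By minimality it is all of $\Lambda$, which is false at $x_0$.
\end{proof}

\section{Properties of the funnel flow}\label{s.flow}

In this section $\Lambda$ is a minimal essential lamination with a spine. It has no compact leaf, so either $\Lambda=M$ or its transversals are Cantor sets. In each leaf of $\TL$ we use upper half plane coordinates $(a,y)$, with the spine at $\infty$. The {\em funnel flow} is $\psi_t(a,y)=(a,e^ty)$. We begin with an analogue of the Margulis measure.

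\begin{lemma}\label{measure}
There are finite measures $\nu$ on the transversals, without atoms and with full support, such that holonomy along a leafwise path from $x$ to $x'$ multiplies $\nu$ by the density $y(x')/y(x)$. If $\gamma\in\Gamma$ preserves a leaf $P$ and its two sides, and translates towards the spine, then $\gamma^nP'\to P$ for all leaves $P'$ near $P$.
\end{lemma}

\begin{proof}
On the cover which orients the leaves, $\psi$ and the horocycle flow generate an action of the affine group. This group is amenable, so there is an invariant probability measure. Project it to $\Lambda$. Its conditional measures on plaques are multiples of $da\,dy/y$, which is $y$ times the area. Normalizing $y=1$ along a transversal defines $\nu$ there, and the transformation rule follows. The support is closed and saturated. An atom would give atoms of unbounded mass along its forward orbit. Finally, the holonomy along the axis of $\gamma$, traversed backwards, contracts $\nu$ uniformly near $P$.
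\end{proof}

Fix a smooth line field transverse to $\Lambda$ in a neighborhood of $\Lambda$. A {\em segment} is a short integral arc with endpoints in $\Lambda$. A {\em gap} is a segment whose interior misses $\Lambda$. A {\em region} is a component of $\MM\setminus\TL$, and its boundary leaves are its {\em sides}. The {\em exterior} of a side is the open half space that it bounds away from the region.

\begin{lemma}\label{regions}
For each $\delta>0$, the points of a region at distance at least $\delta$ from $\TL$ lie in a bounded neighborhood of a geodesic of $\MM$. Each region has at least two sides, and there are finitely many $\Gamma$-orbits of regions with more than two.

A region of the latter kind has finitely many sides, which have a common cyclic stabilizer. Each side is cut into two half planes by its axis, which is an orbit of $\psi$. The half planes are {\em paired} so as to join the sides in a cycle: far from the axes, paired half planes are joined by gaps whose lengths tend to zero.
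\end{lemma}

\begin{proof}
In each chart only finitely many gaps are longer than $\delta$. So the completion of $M\setminus\Lambda$ is, outside a compact set, an interval bundle with short fibers. In particular all but finitely many components are interval bundles, and their lifts have two sides.

Each component has finitely many boundary leaves. They are planes or annuli, because their fundamental groups fix the spine. The gaps pair up their ends, and no end is paired with itself since $M$ is orientable. The end of a plane is not paired with an end of an annulus, since leaves are incompressible. Truncate the ends, cap them with annuli made of gaps, and push inwards. Two planes give a sphere. A cycle of annuli gives a torus which contains an essential curve. This surface bounds a ball or a solid torus in $M$. By the remark after Property \ref{ess}, the connected set $\Lambda$ is not inside it. So the component is the ball or solid torus with the thin ends attached. All assertions follow, a cycle of length one in $\MM$ being excluded by Property \ref{ess}(a).
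\end{proof}

\noindent{\bf For the rest of this section we assume that no region has exactly two sides.}

\begin{lemma}\label{stability}
Move a segment by holonomy while one endpoint follows an orbit of $\psi$.
\begin{enumerate}
\item[(a)] For each $\delta>0$, a sufficiently short segment stays shorter than $\delta$ for all negative time, and its length tends to zero uniformly.
\item[(b)] For some $\delta>0$, no nondegenerate segment stays shorter than $\delta$ for all positive time.
\end{enumerate}
\end{lemma}

\begin{proof}
While the segment is short, each of its points in $\Lambda$ follows a path with $|\dot a|\le\eta y$ and $|\dot y-y|\le\eta y$, where $\eta$ tends to zero with the length. In negative time $y$ decays exponentially along such a path, and the path stays $O(\eta)$-close to an orbit. If the path lies in a side with axis $\{a=0\}$ and $|a|/y\ge1$, then $|a|/y$ grows exponentially in negative time.

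So the $\nu$-measure of the segment decays exponentially. Its gaps start far from the axes and move farther away, so they remain short and their lengths tend to zero. Since $\nu$ has full support, a segment with small measure and only short gaps is short. This proves (a).

In positive time a nonzero measure grows exponentially. A segment of measure zero is a gap. Its endpoints come within bounded distance of an axis, where there are no short gaps. This proves (b).
\end{proof}

Let $\OO$ be the space of orbits of $\psi$ in $\TL$. It is the set of pairs formed by a leaf and an ideal point other than the spine.

\vskip .05in
\noindent{\bf The charts $o(\tau,a)$.} Take a compact interval of orbits in a leaf $P$, and let $P_\tau$ be the leaves crossing a sufficiently small transversal through $P$. Apply Lemma \ref{stability}(a) to the segments based on a horocyclic arc. We find an orbit $o(\tau,a)$ in $P_\tau$ which is backward asymptotic to the orbit $a$ of $P$, and which depends continuously on $(\tau,a)$. Distinct orbits of one leaf are not backward asymptotic in $\MM$, by Property \ref{ess}(a). So $o(\tau,a)$ is unique and is strictly monotone in $a$. This gives a chart of $\OO$.

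For the same reasons, being backward asymptotic defines a homeomorphism $\theta$ between the spaces of orbits of two paired open half planes. If $\tau,\tau'$ bound a gap, then $\theta$ sends $o(\tau,a)$ to $o(\tau',a)$.

\begin{proposition}\label{glue}
Let $\approx$ be a $\Gamma$-invariant equivalence relation on $\TL$, generated by homeomorphisms between paired closed half planes. Suppose that these preserve oriented orbits, that they move points a distance tending to zero away from the axes, and that each class meets each axis at most once. Then $N=\Lambda/\!\approx$ is a closed $3$-manifold and the orbits of $\psi$ project to the orbits of a pseudo-Anosov flow. The leaves project into stable leaves, and the singular orbits are the images of the axes of the sides.
\end{proposition}

\begin{proof}
The relation is closed and has finite classes, so $N$ is compact and metrizable. Let $q:\TL\to\widetilde N=\TL/\!\approx$ be the quotient map. The projected orbits form an oriented regular family of curves. By \cite{Whi33} they are the orbits of a flow, which has local cross sections.

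The orbit space of $\widetilde N$ is a surface. Indeed, in a chart $o(\tau,a)$ the relation just identifies the endpoints of the gaps of a Cantor set, which gives a rectangle. At an orbit contained in a side we get two half disks glued along their diameters. At the axes of a region with $p$ sides we get $p$ half disks glued cyclically along radii.

Fix a small $\delta>0$. For a side $P$ let $\Theta_P\subset P$ be a closed metric neighborhood of the axis, outside which the gluing moves points less than $\delta$. It is forward invariant. By compactness, if $q(x)$ and $q(x')$ are close enough, then one of the following holds:
\begin{enumerate}
\item $d(x,x')<\delta$;
\item for distinct sides $P,P'$ of a region, $x$ is $\delta$-close to $\Theta_P$ and lies in the closed exterior of $P$, and the same holds for $x'$ and $P'$.
\end{enumerate}
Case (2) does not occur for points of one leaf. With Property \ref{ess}(a), this shows that an orbit of $\widetilde N$ meets a small cross section at most once. So cross sections are surfaces, and $N$ is a manifold.

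To prove expansivity, take two orbits whose images, suitably parametrized, remain very close for all time. Suppose that (2) holds at some time and that $x\notin P$. By Lemma \ref{stability}(b) the forward orbit of $x$ follows $\Theta_P$ until it reaches a definite distance from $P$. So it passes through a set $E$ in the exterior of $P$ which is compact modulo the stabilizer of $P$ and does not depend on $x$. The image $q(E)$ is at positive distance from the image of the complement of this exterior, and that complement contains the other orbit. This is a contradiction. So if (2) ever holds, both orbits lie in sides of one region. If (1) always holds, they lie in one leaf by Lemma \ref{stability}(b).

If both orbits are axes of one region, they have the same image. Otherwise (1) holds for all very negative times. If the orbits lie in different sides, they therefore lie in paired half planes, and we replace one of them by the orbit glued to it. We now have two orbits in one leaf at bounded distance in negative time, so they coincide. The flow is expansive, hence pseudo-Anosov, and its stable and unstable leaves are those displayed by the charts.
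\end{proof}

The case $\Lambda=M$ of this proposition finishes the proof of Theorem \ref{funnel}.

\section{The universal circle}\label{s.circle}

From now on $\F$ is as in Theorem \ref{main}, with a Candel metric. Let $\LS$ be the leaf space of $\FF$. For a leaf $L$ let $L^+,L^-\subset\MM$ be its open positive and negative sides, and let $S^1(L)$ be its circle at infinity. These circles form a bundle $E_\infty\to\LS$, topologized by the unit tangent bundle of $\FF$ along transversals.

We follow the construction by leftmost sections of \cite[Section 6]{CD03}. We need to know that sections which meet continue together. To ensure this we discard some markers, and so we go through the construction.

Fix a small $\epsilon>0$. A {\em marker} over a compact interval $I\subset\LS$ is a section of $E_\infty|_I$ given by the ideal points of a continuous family of geodesic rays which remain joined by transversals shorter than $\epsilon$. If a transversal stays short enough along a uniform quasigeodesic ray, straightening gives a marker. We use two facts from \cite[Section 6]{CD03}. Markers which meet agree wherever both are defined. Over any interval, each point of $E_\infty$ lies on a continuous section which crosses no marker.

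The next lemma strengthens Thurston's leaf pocket theorem \cite[Section 5]{CD03}.

\begin{lemma}\label{pocket}
Let $H$ be a half plane in a leaf $L$. On each side of $L$ there is an interval $I\subset\LS$ with endpoint $L$, over which uncountably many markers meet the ideal boundary of $H$.
\end{lemma}

\begin{proof}
The points of $H$ far from $\partial H$ accumulate in $M$ on every point of some minimal set $K$. Seen from such points, the ideal boundary of $H$ fills all but a small angle.

Suppose first that a leaf of $K$ has noncyclic fundamental group. Take three loops generating a Schottky group, and a transversal with coordinate $0$ at their base point. For small $t\neq 0$, at least three of the six generators and inverses map the interval $[0,t]$ into itself. Apply this repeatedly to the successive images, avoiding cancellation. We get at least three first letters, each starting uncountably many infinite reduced words along which $[0,t]$ stays short. These words give distinct markers. A point deep in $H$ lies on a lift of the transversal near $0$. Choose $t$, of either sign, so that $[0,t]$ contains the required one sided neighborhood of this point. For at least one first letter the markers end in the ideal boundary of $H$.

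Otherwise take $h$, $t_*$ and $[t_*,t_1]$ from Lemma \ref{contraction}, with $h$ geodesic. Let $L_*$ be a lift of the leaf through $t_*$. At each point of $L_*$ over $(t_*,t_1)$ there starts a ray which follows the iterates of $h$. Along it a two sided transversal shrinks to zero. The ideal points of these rays are dense in $S^1(L_*)$. For otherwise all the rays starting in some half plane would pass through one compact set. Their starting points are coarsely dense, and each lift of $h$ accounts for at most one maximal ray, so infinitely many lifts of $h$ would meet a compact set.

Choose two of the resulting markers, based at $t_*$, in distinct directions close to that of $h$. After following any of our markers for long enough, the transversal is in a tiny neighborhood of $t_*$ and we can continue along either of these two. Repeating this choice, we find uncountably many markers near any given direction, all over one interval which has $L_*$ in its interior. Since points deep in $H$ accumulate on $t_*$, the lemma follows.
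\end{proof}

Call a marker over $I$ {\em good} if each of its one sided neighborhoods, in the uniform topology, contains uncountably many markers over $I$. All but countably many markers over $I$ are good. So a good marker is a limit from both sides of good markers over $I$. By Lemma \ref{pocket}, the good markers starting upwards at $L$ are dense in $S^1(L)$, and so are those starting downwards.

We lift all sections to the fiberwise universal cover of $E_\infty$, whose fibers are ordered lines. A continuous section is {\em admissible} if it crosses no good marker. If it meets a good marker, it is trapped between the nearby ones and so it follows that marker. Therefore admissibility is preserved by concatenation, as well as by minima, maxima and limits. Density of good markers makes admissible sections equicontinuous. So from each point there is a smallest admissible section going up and a largest one going down. Each of these can be restarted from any of its points without changing it.

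Let $\mu,\mu'$ be distinct limits of one family of leaves $L_t$. An admissible section over the $L_t$ extends continuously to both. Take $x_t,x_t'\in L_t$ converging to points of $\mu,\mu'$. Their distance in $L_t$ tends to infinity. Along a subsequence the directions in which they see each other converge to points $\xi\in S^1(\mu)$ and $\xi'\in S^1(\mu')$. By hyperbolic geometry, an admissible section which is not at $\xi$ in $\mu$ is at $\xi'$ in $\mu'$.

Suppose that the $L_t$ are above $\mu$, and let $s$ be a smallest section going up from $\mu$. It is the limit of the smallest sections $s_n$ starting at points which increase to $s(\mu)$. The values $s_n(\mu')$ lie in the discrete set of lifts of $\xi'$. So for large $n$,
\begin{equation}\label{corner}
s(\mu')=s_n(\mu')\text{ is a lift of }\xi',\quad\text{and}\quad s_n<s\text{ on the leaves $L_t$ near }\mu .
\end{equation}
A symmetric statement holds if the $L_t$ are below $\mu$.

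Given a point over a {\em base leaf}, define its {\em special section} over $\LS$ by following zigzags. Take the smallest section going up and the largest going down, and extend by continuity at jumps. It is admissible, and by construction:

\begin{property}\label{markov}
If two special sections are based on the same closed side of a leaf $L$ and agree at $L$, then they agree on the other side of $L$.
\end{property}

\begin{lemma}\label{total}
If $s,s'$ are special sections then $s\le s'$ everywhere or $s'\le s$ everywhere.
\end{lemma}

\begin{proof}
Suppose that their difference takes both signs. On the zigzag between two leaves with opposite signs there is a leaf $L$ where they agree. By Property \ref{markov} we may assume that $s$ is based in $L^-$ and $s'$ in $L^+$. We show that $s\le s'$ on $L^+$. The symmetric argument gives $s\le s'$ on $L^-$, a contradiction.

Follow a zigzag from $L$ into $L^+$. On upward intervals the inequality persists, since $s$ is smallest. It also persists through a jump from $\mu$ to the top $\mu'$ of a downward interval. If the sections do not meet on this interval, the inequality persists along it and through the next jump. Suppose that they meet at a leaf $L_1$ of it. If $s'$ is based in $L_1^+$, they agree from then on. If not, $s'$ is smallest going up from $L_1$. Then $s'=s$ at $\mu'$ and on the leaves just above it, and \eqref{corner} shows that $s'$ is not smallest going up from $\mu'$. So this case does not occur.
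\end{proof}

The closure of the set of special sections is totally ordered, metrizable and locally compact. Between two distinct elements there is a special section. So it is a line. Its quotient by the deck translation of the fibers is a circle $S$, on which $\Gamma$ acts preserving orientation. Evaluation gives monotone maps $\phi_L:S\to S^1(L)$.

For $x\in L$ let $m_x$ be the pull back by $\phi_L$ of the visual probability measure at $x$. These measures have no atoms, are equivariant, and vary continuously with $x\in\MM$. The union of their supports is dense. An arc is {\em $L$-null} if it has measure zero for $x\in L$. It is {\em null on $L^+$} if this holds for all $x\in L^+$, and likewise for $L^-$. Put
\[ C(L)=\overline{\bigcup_{x\in L^+}\operatorname{supp}m_x}. \]
This set has no isolated points, and it contains $\operatorname{supp}m_x$ for $x\in L$. Two subsets of $S$ are {\em unlinked} if they lie in closed arcs with disjoint interiors.

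\begin{lemma}\label{circle}
\begin{enumerate}
\item[(a)] If $L_1^+\cap L_2^+=\emptyset$ then $C(L_1)$ and $C(L_2)$ are unlinked.
\item[(b)] Let $X$ be an $L$-null closed arc. A point of $C(L)$ in the interior of $X$ cuts it into two arcs, one of which is null on $L^-$. The arc between two such points is null on $L^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x_i\in L_i^+$. The zigzag between their leaves has a jump. By \eqref{corner}, all special sections based at the first leaf have the same ideal point in the second. So $\operatorname{supp}m_{x_1}$ lies in the closure of one complementary interval of $\operatorname{supp}m_{x_2}$. The $m_{x_1}$-measure of each such interval is $0$ or $1$, so it is constant on the connected set $L_1^+$. Hence $C(L_1)$ is unlinked with $\operatorname{supp}m_{x_2}$. Now repeat the argument varying $x_2$.

(b) Let $X_-$ be the closed convex hull in $X$ of the special sections based in $\overline{L^-}$, and define $X_+$ similarly. They cover $X$. By Property \ref{markov}, $X_-$ is null on $L^+$ and $X_+$ is null on $L^-$. A point of $C(L)$ in the interior of $X$ is not interior to $X_-$. So it lies in $X_+$, and $X_+$ contains an endpoint of $X$.
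\end{proof}

\section{The lamination $\Lambda$}\label{s.lam}

If $\LS$ is Hausdorff then $\F$ is transverse to a pseudo-Anosov flow \cite{Cal00, Fen02}. So, reversing the transverse orientation if necessary, {\bf we assume that $\LS$ branches upwards.} The construction in this section, and the fact that the subfoliation does not branch upwards, are due to Calegari \cite{Cal06}. We give the form that we need.

A {\em chord} is a pair of distinct points of $S$. A chord is {\em generating} if it bounds a complementary interval of some $C(L)$. Generating chords do not cross. Indeed, two positive sides are nested, or disjoint, or cover $\MM$, and then the sets $C(L)$ are nested, or unlinked, or cover $S$. Let $\mathcal C$ be the closure of the set of generating chords.

For $\ell\in\mathcal C$ let $D_\ell\subset\LS$ be the open set of leaves $L$ for which neither arc bounded by $\ell$ is $L$-null. For such a leaf $\phi_L(\ell)$ spans a geodesic $[\ell]_L$.

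\begin{lemma}\label{chords}
Let $\ell\in\mathcal C$ and $L\in D_\ell$.
\begin{enumerate}
\item[(a)] Both points of $\ell$ are in $C(L)$.
\item[(b)] If $\ell$ bounds a complementary interval of $C(L_*)$ then $L_*^+\subset L^+$.
\item[(c)] No two leaves of $D_\ell$ have disjoint positive sides.
\end{enumerate}
\end{lemma}

\begin{proof}
If a point of $\ell$ is in a complementary interval of $C(L)$, the other is in its closure, so one arc of $\ell$ is $L$-null. This proves (a). If $\ell\subset C(L')$ and the positive sides of $L$ and $L'$ are disjoint, then one arc of $\ell$ is $L$-null by Lemma \ref{circle}(a). With (a) this proves (c). It also proves (b), since there $L$ must lie in $L_*^-$.
\end{proof}

Let $A$ be an arc bounded by $\ell$. The union of the geodesics $[\ell]_L$ is the closed set $\{x:m_x(A)=1/2\}$. Each component $P$ of this set is a properly embedded plane, which fibers over a component $D(P)$ of $D_\ell$. We call $\ell$ a {\em label} of $P$. A plane may have several labels, but we count it only once. Such planes exist. For if $L_1^+\cap L_2^+=\emptyset$ and $A$ is the closed complementary interval of $C(L_1)$ containing $C(L_2)$, then $m_x(A)$ goes from $0$ on $L_1$ to $1$ on $L_2$.

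The chords whose planes meet a small closed ball give nearly parallel geodesics. So they form a compact linearly ordered set, which embeds in an interval. Each gives one disk near the ball, depending continuously on the chord. Giving the same plane is a closed equivalence relation whose classes are intervals. Therefore the space of pairs $(x,P)$ with $x\in P$, modulo $\Gamma$, is a compact lamination with locally ordered transversals. Let $\Lambda$ be a minimal set of it.

The natural map $\Lambda\to M$ need not be injective, so we split it open. Near its image take a leafwise smooth line field, tangent to $\F$ and nearly orthogonal to the geodesics. Cover the image by finitely many small balls, with a leafwise smooth partition of unity $\rho_i$. On the $i$-th ball let $n_i$ be a unit vector field along the line field. Let $\vartheta_i$ be a continuous function on the planes meeting this ball, strictly increasing in the direction of $n_i$. Move $(x,P)$ along the line field by
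\[ \varepsilon\sum_i\rho_i(x)\,\vartheta_i(P)\,n_i(x). \]
Along an integral arc this displacement is strictly increasing in $P$, and $O(\varepsilon)$-Lipschitz in $x$. So for small $\varepsilon$ we obtain an embedding which respects the order of the labels. From now on $\Lambda$ denotes its image.

The lamination $\Lambda$ is transverse to $\F$. The leaves of $\TL$ are properly embedded planes which meet a small chart at most once. So $\Lambda$ is essential: the leaves are incompressible, none is a sphere or a torus, no ball contains a leaf, and an end compression would lift to a cusp with both sides in one leaf.

Let $\G=\F\cap\Lambda$. In a leaf $P$ its leaf space is $D(P)$, which does not branch upwards by Lemma \ref{chords}(c). By Proposition \ref{spine}, $\Lambda$ has a spine. We fix a Candel metric on $\Lambda$, unrelated to the one on $\F$.

\begin{lemma}\label{polygon}
Every leaf $L$ of $\FF$ meets $\TL$. If $L$ meets a region $V$, then $L\cap V$ is an ideal polygon, bounded by one line in each side of $V$ that $L$ meets. No region has exactly two sides.
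\end{lemma}

\begin{proof}
By transversality, points which are far in $L$ from $L\cap\TL$ are at a definite distance from $\TL$. By Lemma \ref{regions} and the remark after Property \ref{ess}, $L\cap V$ contains no half plane. This gives the first two assertions. If $V$ has two sides, all these polygons are bigons. So the two sides come from the same geodesic in every leaf, and they are the same plane.
\end{proof}

Hence all of Section \ref{s.flow} applies. Note also that if two boundary lines of $L\cap V$ have the same ideal points, then $L\cap V$ is a bigon.

\section{Periodic leaves}\label{s.periodic}

Let $\gamma\in\Gamma$ preserve a leaf $P$ of $\TL$ and its two sides, and translate towards the spine. Choose a side on which $P$ is not isolated, and let $\ell=\{p,q\}$ be the extreme label of $P$ on that side. Let $\ell_0=\{p_0,q_0\}$ be a label of a nearby leaf on that side. By Lemma \ref{measure} the chords $\gamma^n\ell_0$ converge monotonically to $\ell$. The two chords cut $S$ into four consecutive closed arcs
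\[ A=[p,p_0],\qquad O=[p_0,q_0],\qquad B=[q_0,q],\qquad O'=[q,p]. \]
The iterates of $\gamma$ shrink $A$ to $p$ and $B$ to $q$, and they preserve $O'$.

\begin{lemma}\label{nondeg}
Neither $A$ nor $B$ is a point.
\end{lemma}

\begin{proof}
Consider the points $x\in\TL$ for which all labels of all leaves near $x$ share an endpoint $e(x)$. They form an open, saturated, invariant set. If the lemma fails, this set is nonempty and so it is all of $\TL$. The function $e$ is equivariant and locally constant, hence constant at a uniform scale. By Lemma \ref{regions} it has the same value on all sides of a region. So $e$ is constant. By Lemmas \ref{polygon} and \ref{chords}(a), $e\in C(L)$ for every leaf $L$.

There are two disjoint positive sides above a common leaf. By tautness some translate of this leaf lies in one of them, above its boundary. So there are three pairwise disjoint positive sides. Two of the corresponding sets $C(L)$ accumulate on $e$ from the same side. This contradicts Lemma \ref{circle}(a).
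\end{proof}

If $\gamma$ fixes a leaf $\mu$ of $\FF$, we write $\gamma^+$ and $\gamma^-$ for its attracting and repelling points in $S^1(\mu)$.

\begin{lemma}\label{marker}
Let $L_n$ increase to a leaf $\mu$ fixed by $\gamma$, with $\gamma L_n=L_n$ for all $n$ or $\gamma L_{n+1}=L_n$ for all $n$. If $X$ is a $\gamma$-invariant closed arc with $\phi_\mu(X)=\gamma^+$, then $X$ is $L_n$-null for large $n$.
\end{lemma}

\begin{proof}
Let $\tau$ be a transversal through a point of the axis of $\gamma$ in $\mu$. Put $x_n=\tau\cap L_n$ and $x_n'=\gamma\tau\cap L_n$. Seen from $x_n$, the arc $\phi_{L_n}(X)$ shrinks to the limiting direction of $x_n'$. By the formula for the Poisson kernel there is $k>1$ such that, for large $n$,
\[ m_{\gamma^{-1}x_n'}(X)=m_{x_n'}(X)\ge k\,m_{x_n}(X). \]
The point $\gamma^{-1}x_n'$ is $x_n$ or $x_{n+1}$. Since $m_{x_n}(X)\to0$, these numbers vanish for large $n$.
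\end{proof}

\begin{proposition}\label{top}
The element $\gamma$ is positive on $D(P)$.
\end{proposition}

\begin{proof}
Otherwise take a cofinal sequence $L_n$ as in Lemma \ref{order}(ii). Choose $\ell_0$ so close to $\ell$ that $L_0\in D_{\ell_0}$. Applying powers of $\gamma$ and using $\gamma^k\ell_0\to\ell$, we see in both cases that every $L_n$ is in $D_{\ell_0}$, and that the distance between $[\ell]_{L_n}$ and $[\ell_0]_{L_n}$ is bounded.

By Lemma \ref{nondeg}, a generating chord $\ell_1=\{p_1,q_1\}$ close to $\gamma^2\ell_0$ has its endpoints in the interiors of $\gamma A$ and $\gamma B$. Let $L_*$ be a leaf which generates it. Since $L_n\in D_{\ell_1}$, Lemma \ref{chords}(b) gives $L_*^+\subset L_n^+$. So the $L_n$ converge to a leaf $\mu$ on the zigzag from $L_0$ to $L_*$, and $p_1,q_1\in C(\mu)$. As the sequence is cofinal in $D(P)$, we have $\mu\notin D_\ell$.

Neither $O$ nor $O'$ is null on $\mu^-$. So by Lemma \ref{circle}(b),
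\begin{equation}\label{three}
\text{no three of the arcs $A,O,B,O'$ are $\mu$-null.}
\end{equation}
Since $\mu\notin D_\ell$, it follows that $O'$ is $\mu$-null. Let $\xi=\phi_\mu(O')$. The geodesics $[\ell]_{L_n}$ shrink to $\xi$. By the distance bound, $\xi$ is $\phi_\mu(p_0)$ or $\phi_\mu(q_0)$. So one of $A,B$ is $\mu$-null, say $A$. By \eqref{three}, $O$ and $B$ are not.

Thus $C(\mu)$ meets $O$ and contains $\ell_1$. These are separated by the chord $\gamma^{-1}\ell_1\subset C(\gamma^{-1}\mu)$. Both $\mu$ and $\gamma^{-1}\mu$ are limits of the $L_n$, so Lemma \ref{circle}(a) forces $\gamma\mu=\mu$. Hence $\xi=\gamma^\pm$. If $\xi=\gamma^-$ then $B$ is $\mu$-null, because $\gamma^kB$ shrinks to $q$. If $\xi=\gamma^+$ then $O'$ is $L_n$-null for large $n$, by Lemma \ref{marker}. Both are contradictions.
\end{proof}

\begin{proposition}\label{coherent}
For each region $V$, one generator $\gamma$ of the common stabilizer of the sides translates towards the spine in all of them. If $P,P'$ are sides and $D(P)\cap D(P')$ is nonempty, then $\gamma$ is positive on this set.
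\end{proposition}

\begin{proof}
For a side $P$ let $\gamma_P$ be the generator which translates towards its spine. A leaf of $\FF$ which is fixed by $\gamma_P$ and meets $V$ meets exactly two sides, because all boundary lines of its polygon are invariant.

Suppose that $\gamma=\gamma_P$ is not positive on the nonempty set $D(P)\cap D(P')$. Take a sequence $L_n$ in this set as in Lemma \ref{order}(ii). By Proposition \ref{top} it converges in $D(P)$ to a fixed leaf $\mu$. Let $P''$ be the other side that $\mu$ meets. By cofinality $P''\ne P'$, so for large $n$ the leaf $L_n$ meets three sides.

We claim that $\gamma_{P''}=\gamma^{-1}$. Suppose instead that $\gamma_{P''}=\gamma$. Take the exterior labels $\{p,q\}$ and $\{p'',q''\}$ of $P$ and $P''$, named so that $\phi_\mu$ sends $p,p''$ to $\gamma^+$ and $q,q''$ to $\gamma^-$. The two labels are joined by invariant $\mu$-null arcs $X_+$, from $p$ to $p''$, and $X_-$, from $q$ to $q''$. The arc $X_+$ is $L_n$-null by Lemma \ref{marker}. The exterior arcs $B$ at $q$ and $B''$ at $q''$ are shrunk by $\gamma$, so they are $\mu$-null. By Lemmas \ref{nondeg} and \ref{chords}(a), $q$ and $q''$ are points of $C(\mu)$ interior to $B\cup X_-\cup B''$. So $X_-$ is $L_n$-null by Lemma \ref{circle}(b). Hence $L_n\cap V$ is a bigon. This contradiction proves the claim.

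Now suppose that $\gamma_P\ne\gamma_{P'}$ and $D(P)\cap D(P')\neq\emptyset$. One of the two generators is not positive on this set. The claim gives another pair of sides with different generators, whose intersection contains a leaf above all of $D(P)\cap D(P')$. This can be repeated forever, but there are only finitely many pairs. So there is no such pair. Consecutive sides come arbitrarily close, so they meet a common leaf of $\FF$. Hence all the $\gamma_P$ are equal. The claim now gives the second assertion as well.
\end{proof}

\section{Flow lines transverse to $\F$}\label{s.transverse}

We now replace the funnel flow by a flow on $\Lambda$ transverse to $\G$. We work on the double cover which orients the leaves. Orient $\G$ so that the positive side $\alpha^+$ of each leaf $\alpha$ is on its left. Then $\G$ crosses positive transversals from left to right. Let $g_t$ be a flow along $\G$. A {\em tube} is a set $\{|a-a_0|\le Ry\}$ in a leaf of $\TL$. Along a properly embedded ray in a tube, $y$ tends to $0$ or to $\infty$.

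\begin{lemma}\label{rays}
There is $r>0$ such that, in every leaf, each strip $\{|a-a_0|\le ry_0\}$ contains a positive transversal which comes from $y=0$ and ends above the height $y_0$.
\end{lemma}

\begin{proof}
By Property \ref{ess}(c) and Proposition \ref{top}, some leaf contains a closed positive transversal homotopic to a closed orbit of $\psi$. Its backward holonomy is a contraction. So each point of $\Lambda$ near it is the end of a positive transversal ray which spirals onto it in the past. Along these rays $y$ decays at a uniform exponential rate. By minimality their ends meet every leafwise ball of some fixed radius.
\end{proof}

\begin{lemma}\label{sides}
Let $\alpha$ be a leaf of $\G$ in a leaf $P$ of $\TL$. Then $y$ is unbounded on $\alpha^+$, and $\alpha^-$ is not contained in a tube.
\end{lemma}

\begin{proof}
Suppose that $y\le1$ on $\alpha^+$. A positive transversal which ends above height $1$ is contained in $\alpha^-$. Using two rays from Lemma \ref{rays}, we see that $\alpha^+$ lies in a set $\{|a|\le C,\ y\le1\}$. By Lemma \ref{stability}(a), nearby leaves $P'$ stay close to this whole set. The leaf of $\FF$ containing $\alpha$ therefore cuts $P'$ in a line close to $\alpha$, whose positive side lies in a set of the same kind and of comparable size. By minimality one leaf contains two such sets which are disjoint. This is impossible, as $\G$ does not branch upwards.

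Suppose that $\alpha^-$ lies in a tube. Then both ends of $\alpha$ go to the same end of the tube. Far out in this end there are horocyclic arcs of bounded length, with interior in $\alpha^-$, joining a point $x_n$ of the backward ray to a point $x_n'$ of the forward ray. Translate by $\Gamma$ and pass to limits $x,x'$, in one leaf of $\TL$. They lie on different leaves of $\G$, because a leaf of a planar foliation meets a flow box at most once. The limit arc lies in the closed negative side of each of these leaves. So their positive sides are disjoint, the same contradiction.
\end{proof}

\begin{lemma}\label{noback}
There is $R$ such that no arc of $\G$ crosses a tube $\{|a-a_0|\le Ry\}$ from right to left.
\end{lemma}

\begin{proof}
Otherwise take such arcs $\alpha_n$, each contained in its tube, with $R_n\to\infty$. Let $x_n$ be a highest point of $\alpha_n$ and normalize $y(x_n)=1$.

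Suppose that $x_n$ is within bounded flow time of an endpoint of $\alpha_n$. Then $y$ is bounded below at that endpoint, so $|a-a_0|\to\infty$ there. Hence $\alpha_n$ crosses a very wide vertical strip from right to left, at height at most $1$. But it can cross a ray of Lemma \ref{rays} only from left to right.

So, after translations and along a subsequence, the arcs converge to a complete leaf $\alpha\subset\{y\le1\}$. The vertical ray above $x_n$ lies on the negative side of the cross cut $\alpha_n$. Hence $\{y>1\}\subset\alpha^-$, contrary to Lemma \ref{sides}.
\end{proof}

The orbits of $\psi$ in a leaf form an affine line, with coordinate $a$. So a function $f$ on the oriented cover defines an equivariant map $u=a+yf$ from each leaf to its line of orbits, and such maps can be averaged.

\begin{proposition}\label{function}
There is a continuous equivariant map $u:\TL\to\OO$, of the form $u=a+yf$, such that $\frac{d}{dt}u(g_tx)\ge c\,y(g_tx)$ for some constant $c>0$.
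\end{proposition}

\begin{proof}
Put $k_n(x)=y(g_nx)/y(x)$ and $v(x)=(a(g_1x)-a(x))/y(x)$. These are continuous functions on the compact cover. The inequality $u\circ g_1>u$ reads
\begin{equation}\label{ineq}
v+k_1\,(f\circ g_1)-f>0 .
\end{equation}
Suppose that there is no continuous solution. By the Hahn--Banach theorem there is a probability measure $\omega$ such that $\int v\,d\omega\le0$ and $(g_1)_*(k_1\omega)=\omega$. In particular $g_1$ preserves the class of $\omega$, and $\int k_n\,d\omega=1$ for all $n\in\ZZ$.

Define $u^*(x)=\sup_{t\le0}(a-Ry)(g_tx)$. It is nondecreasing along $\G$, and Lemma \ref{noback} gives $|u^*-a|\le Ry$. So $f^*=(u^*-a)/y$ is a bounded Borel function for which the left side of \eqref{ineq} is nonnegative. Its integral is $\int v\,d\omega\le 0$, so it vanishes almost everywhere. Hence for almost every $x$ the function $u^*$ is constant on the leaf $\alpha$ through $x$, and $\alpha$ lies in a tube. By Fatou's lemma, almost surely $k_n(x)$ does not tend to infinity as $n\to\infty$ or as $n\to-\infty$. So $y\to0$ at both ends of $\alpha$. One side of $\alpha$ then lies in the tube and has bounded height. This contradicts Lemma \ref{sides}.

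Take a continuous solution $u_1$ and put $u=\int_0^1u_1\circ g_t\,dt$. Its derivative along $\G$ is $u_1\circ g_1-u_1\ge cy$. Choose the flow so that changing the orientation of the leaves changes $g_t$ to $g_{-t}$. This also reverses $a$. So we can average over the two orientations and obtain a map defined on $\TL$.
\end{proof}

The level sets of $u$ in the leaves form a one dimensional foliation transverse to $\G$. Let $\chi$ be a flow along it, in the positive direction. For $L\in D(P)$ let $U(L)$ be the open interval $u(L\cap P)$.

\begin{proposition}\label{chi}
Each level set of $u$ in a leaf $P$ is a single orbit of $\chi$, along which $y$ goes from $0$ to $\infty$. If $L<L'$ in $D(P)$ then $U(L)\subset U(L')$.
\end{proposition}

\begin{proof}
Let $|f|\le C$. The level set $\{u=u_0\}$ lies in the tube $\{|a-u_0|\le Cy\}$. An orbit meets a flow box at most once, so it spends bounded time in each set $\{n\le\log y\le n+1\}$. Suppose that $y\to0$ on a forward half orbit, or $y\to\infty$ on a backward one. Then there are arbitrarily long orbit segments on which $\log y$ decreases at a definite mean rate. They give an invariant measure, and the ergodic theorem gives an orbit $o$ along which $y$ goes from $\infty$ to $0$. Let $u_0$ be its level.

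Take a leaf $\alpha$ of $\G$ crossing $o$. Its forward ray stays on the side of $o$ where $a$ is smaller, and $u>u_0$ on it. So this ray stays in the tube. On it $u-u_0$ is increasing and at most $2Cy$, so $y\to\infty$. The same holds for the backward ray. Then $\alpha^-$, which contains the upper part of $o$, lies in the tube. This contradicts Lemma \ref{sides}. So all orbits go up, and each has larger values of $u$ on its right. Hence a level set cannot contain two of them.

Suppose that an orbit $o$ crosses $L$ but not $\alpha=L'\cap P$. Then $o\subset\alpha^-$. Say that $o$ is to the left of an orbit $o_1$ which crosses $\alpha$. On the backward ray of $\alpha$ the function $u$ is bounded, so $\int y\,dt<\infty$ and $y\to0$. The part of $\alpha^-$ to the left of $o_1$ is enclosed by this ray and by the backward ray of $o_1$. So it has bounded height, and it cannot contain $o$.
\end{proof}

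Thus a point of $\TL$ is determined by its value of $u$ and its leaf $L$ of $\FF$. This identifies $\TL$ with an open subset of $\OO\times\LS$. The charts of Section \ref{s.flow} give local coordinates $(\tau,u,L)$, in which $\chi$ changes only $L$.

\section{The dynamic blow up}\label{s.blowup}

It remains to glue the sides of each region, respecting both $\F$ and the flow. All choices below are made for one region in each $\Gamma$-orbit, equivariantly for its stabilizer.

Fix a region $V$ and let $\gamma$ be as in Proposition \ref{coherent}. On a side $P$ it acts by $u\mapsto\lambda u$, where $\lambda>1$ depends on $P$. By Proposition \ref{chi} the orbit $\{u=0\}$ crosses exactly the top interval $J_P$ of $D(P)$. We now use this orbit to cut $P$ into half planes.

\begin{lemma}\label{iota}
Let $H\subset P$ and $H'\subset P'$ be paired open half planes. The formula $\iota(u,L)=(\theta(u),L)$ defines a homeomorphism between the parts of $H$ and $H'$ that lie over $D(P)\cap D(P')$. Each orbit of $H$ has an initial ray in this part, which crosses a cofinal set of $D(P)\cap D(P')$. Far from the axis $\iota$ is defined everywhere and moves points a distance tending to zero.
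\end{lemma}

\begin{proof}
Far from the axis, $\iota$ is given in local coordinates by $(\tau,u,L)\mapsto(\tau',u,L)$, where $\tau,\tau'$ bound a short gap. This proves the last assertion, and shows that corresponding orbits cross the same leaves in the distant past. The rest follows from the monotonicity of $U$ in Proposition \ref{chi}.
\end{proof}

Since $\theta$ commutes with $\gamma$, which expands both half lines of orbits, $\theta(u)\to0$ as $u\to0$. Let $J_H=J_{H'}$ be the top interval of $D(P)\cap D(P')$.

\vskip .05in
\noindent{\bf The curves $v(P,J)$.} Call an interval of $\LS$ {\em principal} if it is the top interval of $D(P_1)\cap D(P_2)$ for some sides $P_1,P_2$ of $V$, possibly equal. These exist by Proposition \ref{coherent}, and there are finitely many. A principal interval which meets $D(P)$ is contained in it. We give each one a coordinate $t\in\RR$ with $t(\gamma L)=t(L)+1$.

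Let $J\subset D(P)$ be principal, with $J\ne J_P$. For $L\in J$ we have $0\notin U(L)$ and $U(L)\subset\lambda U(L)$. So $U(L)$ has $0$ as an endpoint, and $J$ belongs to one of the two half planes of $P$. The principal intervals of one half plane are totally ordered, since any two of their leaves are crossed by a common orbit. Put $z=t-\log_\lambda|u|$. After adding a constant to $t$, the side $P$ contains the whole band $\{L\in J,\ |z|\le1\}$. Let $v(P,J)$ be the invariant transversal $\{z=0\}$ in this band. Finally let $v(P,J_P)=\{u=0\}$.

\begin{lemma}\label{principal}
\begin{enumerate}
\item[(a)] No principal interval of a half plane $H$ is below $J_H$.
\item[(b)] Two principal intervals $J<J^+$ which are consecutive in $D(P)$ are consecutive in $D(P'')$ for exactly one other side $P''$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases let $\mu$ be the supremum in $D(P)$ of the lower interval $J$. It is a fixed leaf.

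(a) Suppose that $J<J_H$. The part of $P$ in $\overline{\mu^-}$ is a closed invariant subset of the domain of $\iota$. On it $\iota$ moves points a bounded distance in the leaves of $\FF$. So for $L\in J$ the polygon $L\cap V$ is a bigon bounded by $P$ and $P'$. Then $J$ must be the top interval of $D(P)$, of $D(P')$ or of their intersection. All three are at or above $J_H$.

(b) The leaf $\mu$ meets exactly one other side $P''$, and $J\subset D(P'')$ by openness. The top interval of $D(P)\cap D(P'')$ is principal and above $\mu$, so $J^+\subset D(P'')$.
\end{proof}

So the curves $v(P,J)$ cut $P$ into two {\em outer half planes}, bounded by the curves $v(P,J_H)$, and finitely many {\em strips}. Let $\Sigma_P$ be the closed set between the outer half planes. By Lemma \ref{principal}(b) the strips of all the sides come in pairs.

\begin{lemma}\label{slow}
There are a flow $\chi'$ on $\Lambda$, positively transverse to $\G$, and a continuous equivariant map $u':\TL\to\OO$ preserving leaves, with the following properties.
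\begin{enumerate}
\item[(a)] Each $v(P,J)$ is an orbit. In the strip from $v(P,J)$ to $v(P,J^+)$ the orbits spiral from the first curve to the second.
\item[(b)] The fibers of $u'$ are the sets $\Sigma_P$ and single orbits. On every orbit $y\to\infty$ in positive time.
\item[(c)] The formula $(u',L)\mapsto(\theta(u'),L)$ is a homeomorphism between paired closed outer half planes, and it equals $\iota$ far from the axes.
\end{enumerate}
\end{lemma}

\begin{proof}
We change $\chi$ in a small neighborhood of the projection to $\Lambda$ of a compact annulus around $\Sigma_P/\gamma$. We work in one half plane $H$, say $u\ge0$, with $J_H\neq J_P$. Use the coordinates $(\tau,u,L)$ of the exterior leaves $P_\tau$. Choose a continuous monotone function $s=s(\tau)\ge0$ which vanishes only on $P$, takes equal values at the two ends of each gap, and is divided by $\lambda$ under $\gamma$.

Near the band of a principal interval $J$, the orbits of $\chi$ solve $dz/dt=1$. Replace this by the invariant equation
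\[ dz/dt=\kappa(z,s\lambda^t). \]
Here $\kappa(z,r)$ is continuous, Lipschitz in $z$, takes values in $[0,1]$, and vanishes only at $(0,0)$. For a small $\varepsilon>0$ we ask that $\kappa=1$ if $|z|\ge1$ or $r\ge\varepsilon$, and that $\kappa\ge1/|\log r|$ if $0<r<\varepsilon$. This gives (a).

If $s>0$, an orbit crosses the band in finite time. In the future this holds because $s\lambda^t$ reaches $\varepsilon$. In the past it holds because $\int dt/|\log(s\lambda^t)|$ diverges at $-\infty$. After crossing all the bands of $H$, the coordinate $u$ has changed to $\Delta_s(u)\ge u$. The maps $\Delta_s$ form a continuous equivariant family of increasing homeomorphisms of $[0,\infty)$, equal to the identity where $su\ge\lambda\varepsilon$.

We undo this change as the orbits leave the neighborhood. Let $t$ now be the coordinate of $J_P$, and take $\varepsilon\ll\varepsilon_1\ll1$. In the zone $\varepsilon_1\le s\lambda^t\le2\varepsilon_1$ let the orbits be the level sets of
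\[ (1-\rho)\Delta_s^{-1}(u)+\rho u,\qquad \rho=s\lambda^t/\varepsilon_1-1 . \]
This function is strictly increasing along $\G$. So the new orbits are transverse to $\G$, and each orbit with $s>0$ leaves along the orbit of $\chi$ on which it entered.

Let $u'$ be constant along the new orbits and equal to $u$ where they enter, and let $u'=0$ on $\Sigma_P$. This is continuous. Indeed $0\le u'\le u$, and the orbit of a point close to $\Sigma_P\cap H$ has spent a long time near $v(P,J_H)$, so it entered with small $u$. This gives (b).

In the outer half plane each orbit now crosses exactly the leaves crossed by the initial ray in Lemma \ref{iota}, and the boundary crosses $J_H$. So the formula in (c) is a homeomorphism. It equals $\iota$ far from the axes because the two ends of a gap have the same value of $s$, so they were modified in the same way.
\end{proof}

\noindent{\bf The manifold $N^\sharp$.} Glue paired outer half planes by Lemma \ref{slow}(c). In a strip from $v(P,J)$ to $v(P,J^+)$, each interior orbit crosses all leaves of $J$, of $J^+$ and between them. These orbits are parametrized by their value of $|u|\in(0,\infty)$ on the fixed leaf at the top of $J$. Glue paired strips by preserving $L$ and matching the parameters by an increasing equivariant homeomorphism. Near $v(P,J)$ the parameter tends to $\infty$, and near $v(P,J^+)$ it tends to $0$. So the gluing extends continuously to the boundary curves.

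We obtain a closed invariant equivalence relation $\sim$ on $\TL$ with finite classes. It preserves the leaves of $\FF$ and the oriented orbits of $\chi'$. Equivalent points are at bounded distance in their leaf of $\FF$. Let $N^\sharp=\Lambda/\!\sim$ and $L^\sharp=(L\cap\TL)/\!\sim$. Local coordinates on $\LS$ give local time functions on $N^\sharp$. Combining their increments by a partition of unity, we reparametrize $\chi'$ so that it descends to a flow $\Phi^\sharp$ on $N^\sharp$.

\begin{proposition}\label{same}
The sets $L^\sharp$ project to a foliation of the closed $3$-manifold $N^\sharp$, transverse to $\Phi^\sharp$. Some homeomorphism $M\to N^\sharp$ takes $\F$ to this foliation.
\end{proposition}

\begin{proof}
Consider a polygon $L\cap V$. If $L$ is in no principal interval, each boundary line lies in one strip or outer half plane and is glued to another line. So the polygon is a bigon whose two lines are identified. If $L$ is in a principal interval $J$, each boundary line is cut into two rays by $v(P,J)$. Glued rays are at bounded distance, so they are the two rays at one ideal vertex. The boundary is therefore folded onto a star.

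Partition each polygon into arcs joining equivalent points, together with one central cell in the second case. Choose the arcs short where the polygon is thin. With the remaining points of $L$, this is an upper semicontinuous decomposition into cells, and its quotient is $L^\sharp$. By Moore's theorem $L^\sharp$ is a plane. Flowing a disk of $L^\sharp$ gives a product chart. This proves the first assertion, and the leaf space upstairs is again $\LS$.

The set $L\cap\TL$ is uniformly coarsely dense in $L$, by Lemma \ref{polygon} and compactness. Two of its points are at bounded distance in $L$ if and only if their images are at bounded distance in $L^\sharp$. Indeed, after translating, either condition gives limit points in one leaf, and a path between them lifts to nearby leaves. So the quotient maps give uniform quasi-isometries from $L$ to $L^\sharp$. In particular the new leaves are conformally hyperbolic, and they have a Candel metric \cite{Can93}.

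We obtain equivariant homeomorphisms $S^1(L)\to S^1(L^\sharp)$. They vary continuously with $L$, by the Morse lemma. The Douady--Earle extension \cite{DE86} of a circle homeomorphism is a homeomorphism of the disk, which is natural under isometries and depends continuously on the boundary map. Applying it in every leaf gives an equivariant continuous bijection from $\MM$ to $\TL/\!\sim$. This is the required homeomorphism.
\end{proof}

\begin{proposition}\label{almost}
The flow $\Phi^\sharp$ is a dynamic blow up of a pseudo-Anosov flow.
\end{proposition}

\begin{proof}
Let $Y$ be the image in $\TL/\!\sim$ of the sets $\Sigma_P$ of one region. It has one orbit for each principal interval and one strip for each pair of strips. It is connected, since $J_H=J_{H'}$ for paired half planes. Each strip is cut by a fixed leaf of $\FF$, which separates its two boundary orbits and meets no other strip. So $Y$ is the product of a finite tree with $\RR$.

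Go around the orbit of a principal interval $J$, following the polygon $L\cap V$ for $L\in J$. If $J\ne J_P$, the side $P$ has one incoming and one outgoing piece at $v(P,J)$. If $J=J_P$, both pieces are incoming, and between them is the outgoing half leaf formed by the orbits $o(\tau,0)$. So incoming and outgoing pieces alternate. If there were only two, the polygon would be a bigon whose sides both continue above $J$ in a pair of strips, and $J$ would not be principal.

It remains to collapse $Y$. Choose a continuous function $\vartheta:Y\to\RR$, equivariant for an action of the stabilizer of $V$ by translations in which $\gamma$ adds $1$. By the Tietze theorem we can add to $\log y$ a continuous function on $\Lambda$ so that the sum $\beta$ equals $(\log\lambda)\vartheta$, up to a constant, on each $\Sigma_P$. By Lemma \ref{slow}(b) and compactness, $\beta\circ\chi'_T>\beta+1$ for some large $T$. Hence
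\[ \bar\beta=\frac1T\int_0^T\beta\circ\chi'_t\,dt \]
maps each orbit increasingly onto $\RR$. On $\Sigma_P$ it is an affine function of the corresponding average $\bar\vartheta$ of $\vartheta$, since $\chi'$ descends to $Y$.

The formula $x\mapsto(u'(x),e^{\bar\beta(x)})$ defines a continuous map of $\Lambda$ onto itself, which takes orbits of $\chi'$ to orbits of $\psi$. It collapses each $\Sigma_P$ onto the axis along the level sets of $\bar\vartheta$, and it is injective elsewhere. So it takes $\sim$ to a relation $\approx$ satisfying the hypotheses of Proposition \ref{glue}. We get a pseudo-Anosov flow on a closed manifold $N$, and a map $N^\sharp\to N$ which sends orbits to orbits. Its only nontrivial fibers are the trees $\{\bar\vartheta=\text{const}\}$ over the singular orbits. This map is cell-like, hence a homotopy equivalence. By geometrization and Mostow rigidity it is homotopic to a homeomorphism, which we use to identify $N$ with $N^\sharp$. All the conditions of Definition \ref{d.blowup} hold.
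\end{proof}

\noindent\textbf{Conclusion:} If $\F$ is $\RR$-covered, Theorem \ref{main} is the theorem of Calegari and Fenley. Otherwise Sections \ref{s.circle} to \ref{s.transverse} give a lamination $\Lambda$ with a flow transverse to $\F$, and gluing the sides of its regions, if there are any, gives the flow $\Phi^\sharp$. By Proposition \ref{same} this is a flow on $M$ transverse to $\F$. By Proposition \ref{almost} it is a dynamic blow up of a pseudo-Anosov flow. Theorem \ref{main} is proved. \qed

\end{document}
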